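\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Xt}{\widetilde{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\coker}{\operatorname{coker}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{The entropy of the determinant of a random symmetric matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

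\begin{abstract}
Let $A$ be a uniformly random $n\times n$ symmetric matrix with entries in $\{-1,1\}$. We show that
\[ \PP(\det A=m)=\frac{2^n}{\sqrt{n!}}\,e^{o(n)} \]
for all $m$ outside a set of values of total probability $o(1)$, and that the same is true without the symmetry. For almost every value of the determinant, this is a sharp form of the superexponential bound conjectured by Vu. The proof also applies to Laplacians of random graphs. It shows that the number of spanning trees of an $n$-vertex graph takes $n^ne^{-o(n)}$ different values, which determines the growth rate in a problem of Sedl\'a\v{c}ek.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an $n\times n$ symmetric matrix whose entries on and above the diagonal are independent uniform signs. Its determinant is a multiple of $2^{n-1}$ and typically has absolute value $\sqrt{n!}\,e^{o(n)}$. If it is spread out as evenly as these two constraints permit, then each value should occur with probability about $2^n/\sqrt{n!}=n^{-(1/2+o(1))n}$. The methods developed for the singularity problem give upper bounds of the far larger order $e^{-\Theta(n)}$. In this paper we show that the prediction is correct for almost every value.

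\begin{theorem}\label{thm:main}
Let $A$ be uniformly random among the symmetric $n\times n$ matrices with entries in $\{-1,1\}$, or among all $n\times n$ matrices with entries in $\{-1,1\}$. There is a set $\cT\subset\Z$ with $\PP(\det A\in\cT)=1-o(1)$ such that, uniformly for $m\in\cT$,
\[ \PP(\det A=m)=\frac{2^n}{\sqrt{n!}}\,e^{o(n)}. \]
\end{theorem}

Some values must be excluded, since $\PP(\det A=0)\geq 2^{-n}$. In the case of independent entries, Vu \cite{Vu} conjectured that $\PP(\det A=m)\leq n^{-(1/2+o(1))n}$ for every $m\neq0$. He also posed the much weaker problem of showing that $\det A$ takes superexponentially many values. Theorem~\ref{thm:main} gives the conjectured bound, with the correct exponential factor, outside a set of probability $o(1)$. Together with Hadamard's inequality, it shows that the number of values is $n^{(1/2+o(1))n}$, even among symmetric matrices.

We do not prove Vu's conjecture in full. The set $\cT$ is not explicit, and we obtain no new bound for any one prescribed value.

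\subsection{Spanning trees}
Let $\tau(G)$ be the number of spanning trees of a simple graph $G$. In the 1960s Sedl\'a\v{c}ek \cite{Sed} asked how many values $\tau$ takes on graphs with $n$ vertices. Cayley's formula gives the upper bound $n^{n-2}+1$. An exponential lower bound was first obtained by Chan, Kontorovich and Pak \cite{CKP}, and Alon, Buci\'c and Gishboliner \cite{ABG} improved it to $1.49^n$. We show that the upper bound is correct up to a subexponential factor.

\begin{theorem}\label{thm:trees}
Fix $p\in(0,1)$ and let $G\sim G(n,p)$. There is a set $\cT\subset\Z$ with $\PP(\tau(G)\in\cT)=1-o(1)$ such that $\PP(\tau(G)=m)=(pn)^{-n}e^{o(n)}$ uniformly for $m\in\cT$. Consequently $\tau$ takes $n^ne^{-o(n)}$ different values on the graphs with $n$ vertices.
\end{theorem}

\subsection{History of the problem}
Most work on the atoms of $\det A$ concerns the value $0$. For independent entries, Kahn, Koml\'os and Szemer\'edi \cite{KKS} proved an exponential bound, Tikhomirov \cite{Tik} found the rate $(1/2+o(1))^n$, and Hu, Song and Wu \cite{HSW} recently found the asymptotics. For symmetric matrices, Costello, Tao and Vu \cite{CTV} showed that the singularity probability tends to zero. Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS1} showed that it is exponentially small, and in \cite{CJMS2} they proved the optimal bound
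\[ \PP(\sigma_{\min}(A)\leq\eps n^{-1/2})\leq C\eps+e^{-cn} \]
for the least singular value. The sharp exponential rate in the symmetric case is the subject of the recent preprint \cite{OAI}.

The size of the determinant is also well understood. We will use that
\begin{equation}\label{eq:size} |\det A|=\sqrt{n!}\,e^{o(n)}\quad\text{with probability }1-o(1). \end{equation}
Much more precise results are due to Tao and Vu \cite{TV1} for independent entries and to Bourgade and Mody \cite{BM} for symmetric matrices. On the arithmetic side, Wood \cite{Wood} and Nguyen and Wood \cite{NW1,NW2} determined the limiting structure of the cokernel, and Ferber, Jain, Sah and Sawhney \cite{FJSS} found the rank distribution of a symmetric sign matrix modulo primes as large as $\exp(cn^{1/4})$.

The usual route to an anticoncentration bound is to fix most of the matrix and use the randomness of a bounded number of rows. These rows carry $O(n)$ bits, while the determinant has about $\frac12n\log_2n$ binary digits, so such an argument stops at the exponential scale. Indeed, the best earlier lower bound known to us for the number of values of $\det A$ is Shah's $\Omega(2^n/n)$ \cite{Shah}, obtained by an explicit construction.

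\subsection{The entropy of the determinant}
Both theorems follow from an estimate for Shannon entropy, which we denote by $H$. Fix a finitely supported integer random variable $\zeta$ that takes each of the values $0$ and $1$ with positive probability. We consider three models of an $N\times N$ random matrix $M$.
\begin{itemize}
\item[(S)] $M$ is symmetric, and its entries on and above the diagonal are independent copies of $\zeta$.
\item[(L)] $\zeta$ is Bernoulli with mean $p\in(0,1)$, and $-M$ is the Laplacian of $G(N+1,p)$, on the vertex set $\{0,\ldots,N\}$, with row and column $0$ deleted.
\item[(I)] All entries of $M$ are independent copies of $\zeta$.
\end{itemize}

\begin{theorem}\label{thm:entropy}
In each of these models let $D=|\det M|$ and $\mu(m)=\PP(D=m)$. For all sufficiently large $N$,
\begin{equation}\label{eq:entropy} H(D)\geq \EE\log\max\{D,1\}-N^{5/6}(\log N)^C, \end{equation}
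where $C$ is a constant. Moreover, with probability at least $1-N^{-1/16}$ we have $D\neq0$ and
\begin{equation}\label{eq:atoms} N^{-2}\leq D\,\mu(D)\leq \exp(N^{9/10}). \end{equation}
\end{theorem}

Thus the determinant has nearly the largest entropy possible for an integer of its size. The proof uses no inverse Littlewood--Offord theory beyond a polynomial bound on the least singular value. Its main tool is the entropy form of sumset calculus \cite{KV,Ruz,Tao}, which we apply to variables that are exchangeable rather than independent.

\section{Proof sketch}

\subsection{The shape of the proof}
Let $A=A_n$ be the leading $n\times n$ block of a symmetric $M$, and let $x$ and $a$ be the column and diagonal entry that extend it to $A_{n+1}$. Then
\[ \det A_{n+1}/\det A_n=a-\langle A^{-1}x,x\rangle. \]
In \cite{CJMS2} this quadratic form is studied as a real number. We study it modulo $1$. It then depends only on the class $X$ of $x$ in the cokernel $\cG=\Z^n/A\Z^n$, a group of order $|\det A|$, and we would like to say that $X$ is nearly uniform.

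For a fixed $A$ this is false, as $x$ takes only exponentially many values. So we reveal much less than $A$: only $\det A$ and a small corner of $A^{-1}$. This is enough to identify $\cG$ and to name its elements. We then compare $X$ with the class $E$ of a single basis vector, in two ways.

First, the column $x$ is represented in the next matrix by the basis vector $e_{n+1}$. An excess of $H(X)$ over $H(E)$ therefore makes the entropy of the corner grow with $n$. That entropy is bounded in terms of the size of the determinant, so the excess is usually small.

Second, changing one coordinate of $x$ adds $E$ to $X$ and hardly changes the law of $X$. If $H(X)\approx H(E)$, it follows that these variables have small doubling. Now a vector with uniform $O(\log N)$-digit coordinates is equidistributed in $\cG$, and its binary expansion builds it from only $O(\log N)$ copies of $x$. Small doubling then forces $H(E)\approx\EE\log|\cG|$.

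\subsection{Three complications}
Sumset inequalities require independence, and the classes of different basis vectors are not independent. We make them nearly so by enlarging the revealed corner. This is the pinning argument of Montanari \cite{Mon} and of Raghavendra and Tan \cite{RT}.

Next, the argument above works for most $n$, while we need it for $n=N$. We turn it into a recursion that contracts the entropy deficit at each step.

Finally, a quadratic form on $\cG$ can lose entropy, if $\cG$ is far from cyclic or if $|\cG|$ has many prime factors. We control both effects by changing one diagonal entry of $M$, which essentially preserves the law of the determinant.

\subsection{Outline of the paper}
Section~\ref{sec:prelim} contains definitions and entropy inequalities, and Section~\ref{sec:quasi} the properties of $A_n$ that we need. The two comparisons are made in Sections~\ref{sec:consec} and~\ref{sec:doubling} and combined in Section~\ref{sec:iterate}. In Section~\ref{sec:det} we pass from the cokernel to the determinant. Up to that point we work in models (S) and (L). Section~\ref{sec:final} treats model (I) and deduces the main theorems.

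\section{Key definitions and preliminaries}\label{sec:prelim}

Throughout, $N$ is large, implied constants may depend on $\zeta$, and $\Ot(\cdot)$ hides a power of $\log N$. We set
\[ r=\lceil\log^3N\rceil,\qquad \ell=\lceil N^{1/3}\rceil,\qquad J=\lceil N^{1/2}\rceil, \]
and write $\avg$ for an average over $J\leq j<2J$. Fix an integer $R$ such that $\theta=1/(2R)$ is at most half of each of $\PP(\zeta=0)$ and $\PP(\zeta=1)$.

\subsection{The cokernel}
Let $A_n$ be the leading $n\times n$ block of $M$ and let $d_n=\det A_n$. For $n<N$ let $x\in\Z^n$ consist of the first $n$ entries of column $n+1$. The law of $M$ is invariant under simultaneous permutations of rows and columns; we refer to this as \emph{exchangeability}. Every minor of $M$ has absolute value at most $e^{O(N\log N)}$.

If $d_n\neq0$, put
\[ \cG_n=\Z^n/A_n\Z^n,\qquad B(u,v)=u^TA_n^{-1}v. \]
Then $|\cG_n|=|d_n|$, and $B$ induces a perfect symmetric pairing $\cG_n\times\cG_n\to\Q/\Z$. If $d_n=0$, put $\cG_n=\{0\}$ and $B=0$. In either case define, for $u\in\Z^n$ and $j\geq r$,
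\[ \pi(u)=\big(B(u,e_a)\bmod 1\big)_{a\leq r}\in(\Q/\Z)^r,\qquad \Gamma_{n,j}=\big(d_n,\,(B(e_a,e_b))_{a,b\leq j}\big). \]
The map $\pi$ is a homomorphism, and given $d_n$ there are only $e^{\Ot(N)}$ possibilities for $\pi(u)$. The quantities that we track are
\[ \lambda_n=\EE\log|\cG_n|,\qquad F_{n,j}=H(\Gamma_{n,j}),\qquad h_{n,j}=H\big(\pi(e_{j+1})\mid\Gamma_{n,j}\big). \]

\subsection{Entropy}
We write $I(U;V)$ for mutual information. The following are the inequalities of Ruzsa \cite{Ruz} and of Kaimanovich and Vershik \cite{KV}, with the terms that account for dependence kept in. They also hold with every term conditioned on a further variable.

\begin{fact}
Let $U,V,W$ be finitely supported random elements of an abelian group, with any joint law. Then
\begin{align}
H(U-V)&\leq H(U-W)+H(V-W)-H(W\mid U,V),\label{eq:R}\\
H(U+V+W)&\leq H(U+W)+H(V+W)-H(W\mid U,V)+I(U;V).\label{eq:K}
\end{align}
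\end{fact}

\begin{proof}
If $S$ is a function of $S_1$ and also a function of $S_2$, then $H(S)+H(S_1,S_2)\leq H(S_1)+H(S_2)$. For \eqref{eq:R} take $S_1=(U-W,V-W)$ and $S_2=(U,V)$. For \eqref{eq:K} take $S_1=(U+W,V)$ and $S_2=(V+W,U)$.
\end{proof}

\begin{fact}\label{fact:cont}
Suppose that the laws of $(U,Z)$ and $(U',Z')$ are within $\eps$ in total variation, and that each value of $Z$ leaves at most $K$ possibilities for $U$. Then $H(U\mid Z)\leq H(U'\mid Z')+\eps\log K+\log2$.
\end{fact}

\begin{proof}
Couple the pairs so that they agree outside an event of probability at most $\eps$. Conditioning on whether this event occurs lowers $H(U\mid Z)$ by at most $\log 2$. The event then contributes at most $\eps\log K$, and its complement at most $H(U'\mid Z')$.
\end{proof}

Call an event \emph{negligible} if it has probability $O(N^{-10})$. All variables whose entropy we consider take $e^{O(N^2)}$ values. By Fact~\ref{fact:cont}, ignoring a negligible event therefore changes their entropies by $O(1)$. We use this without further comment.

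\section{Quasirandomness properties}\label{sec:quasi}

Say that $A_n$ is \emph{balanced} if $\PP(x_i=b\mid A_n)\geq\theta$ for all $i\leq n$ and $b\in\{0,1\}$.

\begin{lemma}\label{lem:column}
Let $n<N$. The coordinates of $x$ are independent copies of $\zeta$, and they remain independent given $A_n$. For $b\in\{0,1\}$,
\[ \EE\,\big|\PP(x_i=b\mid A_n)-\PP(\zeta=b)\big|=O\big((N-n)^{-1/2}\big), \]
and $A_n$ is balanced with probability $1-O(Ne^{-\Omega(N-n)})$.
\end{lemma}

\begin{proof}
In model (S), $x$ is independent of $A_n$. In model (L), knowing $A_n$ is the same as knowing the edges inside $[n]$ and, for each $i\leq n$, the number $g_i$ of neighbours of $i$ among the other $N+1-n$ vertices. Given this information, these neighbourhoods are independent uniform sets of the prescribed sizes. So $\PP(x_i=1\mid A_n)=g_i/(N+1-n)$. Since $g_i$ is binomial, the claims follow from the inequalities of Chebyshev and Chernoff.
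\end{proof}

We need one external input. Fix $C_1,C_2>0$, and let $A$ be an $n\times n$ matrix with independent copies of a fixed subgaussian variable of mean zero and positive variance, either everywhere or on and above the diagonal of a symmetric matrix. Let $A^*$ be deterministic, symmetric in the second case, with $\|A^*\|\leq n^{C_1}$. Then there is $C_3$ such that, for large $n$,
\begin{equation}\label{eq:lsv} \PP\big(\sigma_{\min}(A+A^*)\leq n^{-C_3}\big)\leq n^{-C_2}. \end{equation}
This is due to Tao and Vu \cite{TV2} in the first case and to Nguyen \cite{Ngu} in the second. In the next lemma we expose one row and column at a time, as in \cite{CTV}, and handle all primes at once by the ``watch list'' idea of Nguyen and Wood \cite{NW1}.

\begin{lemma}\label{lem:quasi}
There is a constant $C$ such that, for $N/2\leq n\leq N$, the following event $\cE_n$ has negligible complement: $d_n\neq0$, $\|A_n^{-1}\|\leq N^C$, and $e_1,\ldots,e_r$ generate $\cG_n$.
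\end{lemma}

\begin{proof}
In model (S), the first two properties hold for each $n\geq N/3$ by \eqref{eq:lsv}. In model (L) the graph is connected outside a negligible event. Extend $u\in\mathbb{R}^n$ by zero and follow a path from a largest coordinate to the vertex $0$. This gives $-u^TA_nu\geq\|u\|_\infty^2/N\geq\|u\|_2^2/N^2$, as required.

Let $\kappa=\lceil\log^2N\rceil$. Outside a negligible event, $A_m$ is balanced for all $m\leq N-\kappa$. Over any field, a subspace of codimension $s$ has $s$ coordinates that are determined by the others. So given a balanced $A_m$, the next column lies in a specified such subspace with probability at most $(1-\theta)^s$; this is Odlyzko's bound \cite{Odl}.

Let $c_m(\F)$ be the corank of $A_m$ over a field $\F$. Always $c_{m+1}\leq c_m+1$, and $c_{m+1}=c_m-1$ if the next column is outside the column space of $A_m$. Hence, outside a negligible event, $c_m(\Q)$ decreases whenever it is at least $\kappa$, and so $c_m(\Q)\leq\kappa$ for all $m\leq N-\kappa$. If $c_m(\Q)\leq\kappa$, then every prime $p$ with $c_m(\F_p)>\kappa$ divides a fixed non-zero minor of $A_m$ of order $m-\kappa$. There are $O(N\log N)$ such primes, and they are determined by $A_m$. A union bound over them and over $m$ shows that, outside a negligible event,
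\[ c_m(\F_p)\leq\kappa+1\qquad\text{for all primes }p\text{ and all }m\leq N-\kappa. \]

Put $n'=n-r$. The quotient of $\cG_n$ by $e_{n'+1},\ldots,e_n$ is the quotient of $\cG_{n'}$ by columns $n'+1,\ldots,n$ of $M$, restricted to their first $n'$ coordinates. Fix one of the $O(N\log N)$ primes $p$ dividing $d_{n'}\neq0$, and reveal $A_{n'+1},\ldots,A_{n'+\lfloor r/2\rfloor}$ in turn. While the restricted columns seen so far fail to span $\F_p^{n'}$, and the current block is balanced, the next column enlarges their span with conditional probability at least $\theta$. At most $\kappa+1$ enlargements are needed, so they occur except with probability $e^{-\Omega(r)}$. Thus the quotient is trivial outside a negligible event. By exchangeability the same holds for $e_1,\ldots,e_r$.
\end{proof}

Suppose that $d_n\neq0$ and that $e_1,\ldots,e_r$ generate $\cG_n$. Since the pairing is perfect, $\pi$ is injective on $\cG_n$, and its image is generated by $\pi(e_1),\ldots,\pi(e_r)$. Thus $\Gamma_{n,r}$ determines a copy of $\cG_n$ together with its pairing. From $\Gamma_{n,r}$ and $\pi(u)$ we can find integers $c_a$ with $u\equiv\sum_{a\leq r}c_ae_a$ in $\cG_n$. It follows that
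\begin{equation}\label{eq:names}
\Gamma_{n,j}\text{ and }\pi(u)\text{ determine }B(u,u),\,B(u,e_1),\ldots,B(u,e_j)\text{ modulo }1.
\end{equation}
Whether this supposition holds can be read from $\Gamma_{n,r}$: it says that $\pi(e_1),\ldots,\pi(e_r)$ generate a group of order $|d_n|$.

\section{Comparing consecutive minors}\label{sec:consec}

\begin{lemma}\label{lem:consec}
Let $N/2\leq n\leq N$ and $r\leq j\leq 4J$. Then $h_{n,j}$ is non-increasing in $j$, we have $h_{n,j}\leq\lambda_n+O(1)$, and
\begin{equation}\label{eq:increment} h_{n,j}\leq F_{n,j+1}-F_{n,j}\leq h_{n,j}+O(j\log N). \end{equation}
If $n<N$, then $|\lambda_{n+1}-\lambda_n|=O(\log N)$ and
\begin{equation}\label{eq:step} H\big(\pi(x)\mid\Gamma_{n,j}\big)\leq F_{n+1,j+1}-F_{n,j}+O(1). \end{equation}
\end{lemma}

\begin{proof}
By exchangeability, $h_{n,j}=H(\pi(e_{j+2})\mid\Gamma_{n,j})\geq h_{n,j+1}$. On $\cE_n$ the element $\pi(e_{j+1})$ lies in a group of order $|\cG_n|$ determined by $\Gamma_{n,j}$, which gives $h_{n,j}\leq\lambda_n+O(1)$.

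The middle term of \eqref{eq:increment} is $H(\Gamma_{n,j+1}\mid\Gamma_{n,j})$, and $\Gamma_{n,j+1}$ determines $\pi(e_{j+1})$. Conversely, on $\cE_n$ the new entries of $\Gamma_{n,j+1}$ are at most $N^C$ in absolute value, and by \eqref{eq:names} they are determined modulo $1$ by $\Gamma_{n,j}$ and $\pi(e_{j+1})$. This proves \eqref{eq:increment}.

On $\cE_n\cap\cE_{n+1}$ put $w=A_n^{-1}x$ and $s=M_{n+1,n+1}-x^Tw=d_{n+1}/d_n$. Then
\[ A_{n+1}^{-1}=\begin{pmatrix}A_n^{-1}+s^{-1}ww^T&-s^{-1}w\\-s^{-1}w^T&s^{-1}\end{pmatrix}. \]
Both $|s|$ and $|s|^{-1}$ are at most $N^{O(1)}$, which bounds $\lambda_{n+1}-\lambda_n$. Also, $d_{n+1}$ and the block of $A_{n+1}^{-1}$ indexed by $\{1,\ldots,j,n+1\}$ determine $s,w_1,\ldots,w_j$, and hence $\Gamma_{n,j}$ and $\pi(x)$. By exchangeability these data have entropy $F_{n+1,j+1}$. This proves \eqref{eq:step}.
\end{proof}

\section{Small doubling in the cokernel}\label{sec:doubling}

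The goal of this section is to show that a random column has noticeably more entropy than a basis vector, unless the basis vector is already close to uniform.

\begin{prop}\label{prop:growth}
There is a constant $c>0$ such that, for $N/2\leq n\leq N-\ell$,
\[ \avg\big(H(\pi(x)\mid\Gamma_{n,j})-h_{n,j}\big)\geq\frac{c}{\log N}\,\avg\,(\lambda_n-h_{n,j})-\Ot(N^{5/6}). \]
\end{prop}

We fix $n$ and drop it from the notation, writing $A$, $\Gamma_j$ and $h_j$.

\subsection{Building a uniform element from columns}
Let $k=\lceil5\log_2N\rceil$. For $0\leq b<k$ take a uniform vector $\sigma_b\in\{-1,1\}^n$ and a uniform colouring of $[n]$ with $R$ colours, all independent of each other and of $A$. For each colour $t$ define vectors $x^{b,t,+}$ and $x^{b,t,-}$ as follows.

Suppose that $A$ is balanced. If $i$ has colour $t$ in the $b$th colouring, set $x^{b,t,\pm}_i=(1\pm\sigma_{b,i})/2$. Otherwise give both vectors the same $i$th coordinate, sampled independently from the law of $x_i$ given $A$, with mass $\theta$ removed from each of $0$ and $1$ and then renormalised. If $A$ is not balanced, let all the vectors equal one sample of $x$ given $A$.

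Each of these vectors has the same joint law with $A$ as $x$ does, and the whole construction is exchangeable. Let $\bX$ be the list of the $2Rk$ elements $\pi(x^{b,t,\pm})$, and put
\[ V^*=\sum_{b<k}2^b\sum_{t\leq R}\big(\pi(x^{b,t,+})-\pi(x^{b,t,-})\big). \]

\begin{lemma}\label{lem:uniform}
We have $H(V^*\mid A)\geq\lambda_n-O(r)$.
\end{lemma}

\begin{proof}
When $A$ is balanced, $V^*=\pi(\sum_b2^b\sigma_b)=2\pi(z)-(2^k-1)\pi(\mathbf 1)$, where $z$ is uniform on $\{0,\ldots,2^k-1\}^n$ and independent of $A$. If $d_n\neq0$, each class of $\cG_n$ has a representative $u\in A[0,1)^n$, and $\|u\|_1=O(N^2)$. The laws of $z$ and $z+u$ are within $\|u\|_1/2^k$ in total variation. Averaging over the classes, we see that the class of $z$ is within $O(N^{-3})$ of uniform. On $\cE_n$ the map $\pi$ is injective on $\cG_n$, and doubling in $(\Q/\Z)^r$ is $2^r$-to-one. The lemma follows.
\end{proof}

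\subsection{Approximate independence}
Put $h'_j=H(\pi(e_{j+1})\mid\Gamma_j,\bX)$ and $\iota_j=h_j-h'_{j+2}\geq0$.

\begin{lemma}\label{lem:pin}
We have $\avg\iota_j=\Ot(N^{1/2})$. Moreover, each of $\pi(e_{j+1}),\pi(e_{j+2}),\pi(e_{j+3})$ has entropy at least $h_j-\iota_j$ given $\Gamma_j$, $\bX$ and the other two.
\end{lemma}

\begin{proof}
We have $h_j-h'_j=I(\bX;\pi(e_{j+1})\mid\Gamma_j)\leq I(\bX;\Gamma_{j+1}\mid\Gamma_j)$. By the chain rule, the sum of these over $J\leq j<2J$ is at most $H(\bX\mid\Gamma_J)=\Ot(N)$. The sum of $h'_j-h'_{j+2}$ telescopes and is also at most $\Ot(N)$. This gives the first claim. The second holds for $\pi(e_{j+3})$ because $\Gamma_{j+2}$ determines $\Gamma_j$, $\pi(e_{j+1})$ and $\pi(e_{j+2})$. It holds for the other two by exchangeability.
\end{proof}

Now fix $J\leq j<2J$ and write $h=h_j$ and $\iota=\iota_j$. Let $E,E',E''$ be the three elements in Lemma~\ref{lem:pin}. Let $x$ stand for any one of the vectors $x^{b,t,\pm}$, and put $X=\pi(x)$. \emph{For the rest of this section all entropies and mutual informations are conditioned on $\Gamma_j$.}

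\begin{lemma}\label{lem:overwrite}
Let $x'$ be obtained by overwriting $x_{j+2},x_{j+3}$ with fixed values $b,b'\in\{0,1\}$. Then the laws of $(\Gamma_j,E,\pi(x'))$ and $(\Gamma_j,E,X)$ are within $O(N^{-1/6})$ in total variation.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the event $\{x_{j+2}=b,\ x_{j+3}=b'\}$. By Lemma~\ref{lem:column}, the law of $x'$ given $A$ is the law of $x$ given $A$ and $\mathcal F$. By the same lemma, conditioning on $\mathcal F$ moves the law of $A$ by $O(\ell^{-1/2})$. It remains to see that conditioning on $\mathcal F$ has little effect on $(\Gamma_j,E,X)$.

This triple is unchanged by permutations of the indices greater than $j+1$. So, for its law, conditioning on $\mathcal F$ is the same as reweighting by $\phi/\EE\phi$, where $\phi$ is the proportion of ordered pairs of distinct such indices on which $x$ takes the values $(b,b')$. The coordinates of $x$ are independent copies of $\zeta$, so $\EE|\phi/\EE\phi-1|=O(N^{-1/2})$.
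\end{proof}

\subsection{The sumset argument}
Choose $\eta=\Ot(N^{5/6})$, independently of $n$ and $j$, large enough to dominate the error that Fact~\ref{fact:cont} gives in Lemma~\ref{lem:overwrite} and all errors of size $O(r)$. Define
\[ \delta=H(X)-h+5(\iota+\eta). \]

\begin{lemma}\label{lem:doubling}
We have $\delta\geq\iota+\eta$, $H(E-E')\leq h+\delta$ and $H(X-E)\leq h+2\delta$.
\end{lemma}

\begin{proof}
Let $\Xt=\pi(x')$, where $x'$ has both coordinates overwritten by $1$. Then $\Xt-E'$ and $\Xt-E''$ correspond to the values $(0,1)$ and $(1,0)$. By Lemma~\ref{lem:overwrite},
\[ H(\Xt),\ H(\Xt-E'),\ H(\Xt-E'')\leq H(X)+\eta,\qquad H(X-E)\leq H(\Xt-E)+\eta. \]
We can recover $X$ from $\Xt,E',E''$ and the two overwritten coordinates. So Lemma~\ref{lem:pin} gives
\[ H(\Xt,E,E',E'')\geq H(X)+3h-3\iota-\eta. \]
By subadditivity, it follows that
\[ H(\Xt\mid E',E'')\geq H(X)-3\iota-\eta,\qquad H(E'\mid\Xt,E)\geq h-3\iota-2\eta. \]

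Now \eqref{eq:R}, with $W=\Xt$, gives $H(E'-E'')\leq H(X)+3(\iota+\eta)$. By exchangeability this proves the second claim. It also proves the first, since $H(E'-E'')\geq H(E'\mid E'')\geq h-\iota$. Finally \eqref{eq:R}, with $W=E'$, gives
\[ H(X-E)\leq\eta+H(\Xt-E')+H(E-E')-H(E'\mid\Xt,E)\leq H(X)+\delta+3\iota+4\eta\leq h+2\delta.\qedhere \]
\end{proof}

For an integer combination $U$ of the elements of $\bX$, define $\|U\|=H(U-E)-h$. By exchangeability we may use $E'$ in place of $E$. Lemma~\ref{lem:doubling} says that $\|U\|\leq2\delta$ for each element $U$ of $\bX$. The second bound below is a version of Bukh's argument for sums of dilates \cite{Bukh}; see \cite{GGMT} for its entropy form with independent variables.

\begin{lemma}\label{lem:norm}
For any two such combinations, $\|U\pm V\|\leq\|U\|+\|V\|+4\delta$ and $\|2U\|\leq\|U\|+7\delta$.
\end{lemma}

\begin{proof}
We use Lemmas~\ref{lem:pin} and~\ref{lem:doubling} throughout. By \eqref{eq:K} with $W=-E$,
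\[ H(V+E'-E)\leq H(V-E)+H(E'-E)-(h-\iota)+\iota\leq h+\|V\|+3\delta, \]
and the same holds with $E$ and $E'$ exchanged. Applying \eqref{eq:R} to $(U,\,E\mp V,\,E')$ gives
\[ H(U\pm V-E)\leq(h+\|U\|)+(h+\|V\|+3\delta)-(h-\iota), \]
which is the first bound.

By \eqref{eq:K} with $W=E$, we have $H(E-E'-E'')\leq h+4\delta$. Then \eqref{eq:R}, applied to $(E-E',E',E'')$, gives
\[ H(E-2E')\leq(h+4\delta)+(h+\delta)-(h-\iota)\leq h+6\delta. \]
Since doubling is $2^r$-to-one, $H(2E'\mid U,E)\geq h-\iota-\eta$. So \eqref{eq:R}, applied to $(2U,E,2E')$, gives
\[ H(2U-E)\leq H(2(U-E'))+H(E-2E')-(h-\iota-\eta)\leq h+\|U\|+7\delta.\qedhere \]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:growth}]
Horner's rule builds $V^*$ from the elements of $\bX$ by $O(k)$ doublings, additions and subtractions, using each element once. So $\|V^*\|\leq O(k\delta)$ by Lemma~\ref{lem:norm}. By Lemmas~\ref{lem:uniform} and~\ref{lem:pin},
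\[ \lambda_n-\eta\leq H(V^*)\leq H(V^*\mid E)+\iota\leq H(V^*-E)+\iota\leq h+O(k\delta). \]
Therefore $\delta\geq c(\lambda_n-h)/\log N$ for a constant $c>0$. Substitute the definition of $\delta$, average over $j$, and use the bound on $\avg\iota_j$.
\end{proof}

\section{Iterating the comparison}\label{sec:iterate}

We can now show that a basis vector is nearly uniform in the cokernel of $M$ itself.

\begin{prop}\label{prop:top}
We have $\lambda_N-h_{N,r}\leq\Ot(N^{5/6})$.
\end{prop}

\begin{proof}
Define the two deficits
\[ \Delta_n=\avg\,(\lambda_n-h_{n,j}),\qquad T_n=\avg\big((j+1)\lambda_n-F_{n,j+1}\big). \]
By \eqref{eq:increment} and monotonicity, $F_{n,j+1}\geq(j+1-r)h_{n,j}$. Since $h_{n,j}\leq\lambda_n+O(1)$ and $\lambda_n=\Ot(N)$, this gives
\begin{equation}\label{eq:TD} T_n\leq2J\Delta_n+\Ot(N). \end{equation}
Next, \eqref{eq:increment} and \eqref{eq:step} give
\[ H(\pi(x)\mid\Gamma_{n,j})-h_{n,j}\leq F_{n+1,j+1}-F_{n,j+1}+O(J\log N). \]
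As $|\lambda_{n+1}-\lambda_n|=O(\log N)$, the average of the right-hand side is $T_n-T_{n+1}+O(J\log N)$. Combining this with Proposition~\ref{prop:growth} and \eqref{eq:TD}, we obtain
\[ T_{n+1}\leq\Big(1-\frac{c}{2J\log N}\Big)T_n+\Ot(N^{5/6})\qquad\text{for }N/2\leq n\leq N-\ell. \]
Initially $T_n\leq\Ot(JN)$, and the recursion runs for $\Omega(N)$ steps. Hence $T_{N-\ell}\leq\Ot(JN^{5/6})$.

We cross the last $\ell$ steps crudely. Choose $J\leq j<2J$ with $F_{N-\ell,j+1}\geq(j+1)\lambda_{N-\ell}-T_{N-\ell}$. By \eqref{eq:step} we have $F_{m+1,i+1}\geq F_{m,i}-O(1)$, and therefore
\[ F_{N,j+1+\ell}\geq(j+1)\lambda_N-\Ot(JN^{5/6}). \]
On the other hand $F_{N,r}=\Ot(N)$, since $\Gamma_{N,r}$ is determined by $r^2+1$ minors. So \eqref{eq:increment} and monotonicity give
\[ F_{N,j+1+\ell}\leq\Ot(N)+(j+1+\ell)\big(h_{N,r}+O(J\log N)\big)\leq(j+1)h_{N,r}+\Ot(\ell N). \]
Since $\ell N=O(JN^{5/6})$, the proposition follows on dividing by $j+1$.
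\end{proof}

\section{From the cokernel to the determinant}\label{sec:det}

Write $\omega(m)$ for the number of distinct primes dividing $m$, with $\omega(0)=0$. We first record how a quadratic form acts on an exactly uniform element.

\begin{lemma}\label{lem:quad}
Let $\cG$ be a finite abelian group of exponent $f$ with a perfect symmetric pairing $B$. Let $y\in\cG$ be uniform, and let $q(y)$ be the denominator of $B(y,y)\in\Q/\Z$.
\begin{enumerate}
\item If $s\in\Q/\Z$ has denominator $q$, then $\PP(B(y,y)=s)\leq2\cdot4^{\omega(q)}/q$.
\item We have $\log\EE\,(f/q(y))^{1/4}=O(1+\omega(f)^{4/5})$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) we may assume that $q\mid f$. Multiplication by a unit $u$ modulo $f$ preserves the law of $y$ and multiplies $B(y,y)$ by $u^2$. So all the values $u^2s$ are equally likely. There are at least $\varphi(q)/2^{\omega(q)+1}$ of them, and $\varphi(q)\geq q/2^{\omega(q)}$.

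For (2), squaring and differencing gives $|\EE\,e^{2\pi itB(y,y)}|^2\leq\PP(2ty=0)=1/|2t\cG|$ for each integer $t$. If $m\mid f$ and $t=af/m$, then $|2t\cG|\geq m/\gcd(m,2a)$. Since $f/q(y)=m$ implies that $(f/m)B(y,y)=0$, we get
\[ \PP(f/q(y)=m)\leq\frac1m\sum_{a=1}^m\Big(\frac{2\gcd(m,a)}{m}\Big)^{1/2}\leq\Big(\frac2m\Big)^{1/2}\sum_{g\mid m}1=O(m^{-9/20}). \]
Thus $\EE\,(f/q(y))^{1/4}\leq O(1)\prod_{p\mid f}(1-p^{-1/5})^{-1}$, and $\sum_{p\mid f}p^{-1/5}=O(\omega(f)^{4/5})$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:entropy} in models \textup{(S)} and \textup{(L)}]
Let $\xi$ be the entry $M_{NN}$ in model (S), and the indicator of the edge $\{0,N\}$ in model (L). For each value $b$ of $\zeta$, let $M^b$ be the matrix obtained by setting $\xi=b$. It has the law of $M$ conditioned on $\xi=b$, and $M^1=M^0\pm e_Ne_N^T$. We use a superscript $b$ for the objects attached to $M^b$. In particular $d^b$ is its determinant, $Z^b$ its version of $\Gamma_{N,r}$, and $E^b$ its version of $\pi(e_N)$.

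\medskip
\noindent\emph{Step 1: conditioning on $\xi$.} Put $K^b=\EE\log|\cG^b|-H(E^b\mid Z^b)$. Up to $O(1)$, this is the average Kullback--Leibler divergence of the law of $E^b$ given $Z^b$ from the uniform law on $\cG^b$. In particular $K^b\geq-O(1)$. By exchangeability,
\[ \sum_b\PP(\xi=b)K^b=\lambda_N-H(\pi(e_N)\mid\Gamma_{N,r},\xi)\leq\lambda_N-h_{N,r}+O(1). \]
So Proposition~\ref{prop:top} gives $K^0,K^1\leq\Ot(N^{5/6})$.

\medskip
\noindent\emph{Step 2: the denominator is large.} Let $f^b$ be the exponent of $\cG^b$, and let $q^b$ be the denominator of $s^b=B^b(e_N,e_N)$. Recall the Gibbs inequality $\EE_P\,g\leq D_{\mathrm{KL}}(P\|Q)+\log\EE_Q\,e^g$. We apply it given $Z^b$, with $g=\frac14\log(f^b/q^b)$; this is a function of $Z^b$ and $E^b$ by \eqref{eq:names}. By Lemma~\ref{lem:quad}(2) and the bound $\omega(f^b)=O(N\log N)$,
\begin{equation}\label{eq:fq} \EE\log(f^b/q^b)\leq\Ot(N^{5/6})\qquad\text{for }b=0,1. \end{equation}

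Now work on the event that $\cE_N$ holds for both $M^0$ and $M^1$. The matrix determinant lemma gives $d^1/d^0=1\pm s^0$ and $d^0/d^1=1\mp s^1$. Thus $q^0$ and $q^1$ are, up to sign, the denominator and numerator of one reduced fraction, and so they are coprime.

The groups $\cG^0/\langle e_N\rangle$ and $\cG^1/\langle e_N\rangle$ coincide. The exponent of this group divides $\gcd(f^0,f^1)$, which by coprimality divides $(f^0/q^0)(f^1/q^1)$. The group has $r$ generators, and $e_N$ has order at most $f^0$ in $\cG^0$. Hence
\[ |d^0|\leq f^0\big((f^0/q^0)(f^1/q^1)\big)^r. \]
Together with \eqref{eq:fq}, this gives $\EE\log q^0\geq\EE\log|\cG^0|-\Ot(N^{5/6})$.

\medskip
\noindent\emph{Step 3: a lower bound for the entropy.} Given $Z^0$, the value $s^0\bmod1$ is a function of $E^0$, and it is also a function of $d^1$. Passing to a function does not increase divergence. So Lemma~\ref{lem:quad}(1) gives
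\[ H(d^1)\geq H(s^0\bmod1\mid Z^0)\geq\EE\log q^0-(\log4)\,\EE\,\omega(d^0)-K^0-O(1). \]

The laws of $d^0$ and $d^1$ are within $O(N^{-1/2})$ of the law of $\det M$. Indeed, $\det M$ is invariant under permutations of $[N]$. So conditioning on $\xi=b$ reweights its law by the proportion of diagonal entries, or of edges at $0$, whose value is $b$, divided by $\PP(\zeta=b)$. Since $\log|\cG_N|$ and $\omega(D)$ are $\Ot(N)$, Fact~\ref{fact:cont} and Step 2 now give
\begin{equation}\label{eq:lower} H(D)\geq\EE\log\max\{D,1\}-(\log4)\,\EE\,\omega(D)-\Ot(N^{5/6}). \end{equation}

\medskip
\noindent\emph{Step 4: removing the prime factors.} Let $L=e^{O(N\log N)}$ be a deterministic upper bound for $D$. By Mertens' theorem,
\[ \sum_{1\leq m\leq L}\frac{16^{\omega(m)}}m\leq\prod_{p\leq L}\Big(1+\frac{16}{p-1}\Big)=N^{O(1)}. \]
Comparing the law of $D$ with these weights, we find that
\[ H(D)\leq\EE\log\max\{D,1\}-(\log16)\,\EE\,\omega(D)+O(\log N). \]
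With \eqref{eq:lower} this shows that $\EE\,\omega(D)\leq\Ot(N^{5/6})$. Substituting back into \eqref{eq:lower} proves \eqref{eq:entropy}.
\end{proof}

\section{Proofs of the main theorems}\label{sec:final}

\subsection{Independent entries}
In model (I) the block $A_n$ is extended by a column $x$ and a row $y^T$, which are independent of each other and of $A_n$. We repeat the proof with pairs of vectors. Replace $\Z^n$ by $\Z^n\times\Z^n$, the vector $e_i$ by $(e_i,e_i)$, and $x$ by $(x,y)$. Let $\Gamma_{n,j}$ still consist of $d_n$ and the leading $j\times j$ block of $A_n^{-1}$, and put
\[ \cG_n=\coker A_n\times\coker A_n^T,\qquad \pi(u,v)=\big((A_n^{-1}u)_a,\,(v^TA_n^{-1})_a\big)_{a\leq r}\bmod1. \]
The quadratic form is now $(u,v)\mapsto v^TA_n^{-1}u$, which comes from a perfect pairing between the two cokernels. The changes are as follows.

In Lemma~\ref{lem:quasi}, the corank decreases when $x$ is outside the column space and $y$ is outside the row space, so the failure probabilities at most double. The conclusion is that the first $r$ standard basis vectors generate each of the two cokernels. Then $\pi$ is injective on $\cG_n$, its image is determined by $\Gamma_{n,r}$, and \eqref{eq:names} holds for both rows and columns of $A_n^{-1}$. In Lemma~\ref{lem:consec}, the vector $w^T$ in the block inverse becomes $y^TA_n^{-1}$.

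In Section~\ref{sec:doubling}, the signs and colours are assigned to all $2n$ coordinates, and doubling is $2^{2r}$-to-one. In Lemma~\ref{lem:overwrite} we overwrite $x_i$ and $y_i$ by the same value. Section~\ref{sec:iterate} is unchanged.

Lemma~\ref{lem:quad} holds for the new quadratic form. Part (1) has the same proof, and in part (2) the exponential sum equals $1/|t\coker A_n|\leq\gcd(m,a)/m$. In Step 2 of Section~\ref{sec:det} we take quotients of $\coker M^0$ and $\coker M^1$ by the standard basis vector $e_N$. In Steps 2 and 3, the orders $|\cG^0|$ and $|\cG_N|$ are accordingly replaced by the orders of the single cokernels. This proves \eqref{eq:entropy} in model (I).

\subsection{From entropy to atoms}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
It remains to prove \eqref{eq:atoms}. The event $D=0$ is negligible. Let $Y=\log(D\mu(D))$ when $D\neq0$, and $Y=0$ otherwise. By \eqref{eq:entropy} we have $\EE Y\leq\Ot(N^{5/6})$. Also
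\[ \EE\,e^{-Y}\leq1+\sum_{1\leq m\leq L}\frac1m=O(N\log N). \]
So $\PP(Y<-2\log N)=\Ot(N^{-1})$, and by Jensen's inequality $\EE\max\{-Y,0\}=O(\log N)$. It follows that $\EE\max\{Y,0\}=\Ot(N^{5/6})$. Markov's inequality now gives $\PP(Y>N^{9/10})=\Ot(N^{-1/15})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Change the signs of rows and columns so that the first row and column of $A$ consist of ones. In the symmetric case, do this by multiplying $A$ by $A_{11}$ and then conjugating by a diagonal sign matrix. The remaining entries are still independent uniform signs, subject to the symmetry. Subtracting the first row from the others shows that $|\det A|=2^{n-1}|\det M|$, where $M$ follows model (S) or (I) with $N=n-1$ and $\zeta$ uniform on $\{0,1\}$.

By \eqref{eq:atoms} and \eqref{eq:size}, with probability $1-o(1)$ the value $m$ of $\det A$ satisfies $|m|=\sqrt{n!}\,e^{o(n)}$ and
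\[ \PP(\det A=m)\leq\exp(n^{9/10})\,2^n/|m|. \]
There are at most $K=2^{-n}\sqrt{n!}\,e^{o(n)}$ multiples of $2^{n-1}$ of this size. Those with probability below $1/(nK)$ have total probability at most $1/n$. We discard them and let $\cT$ consist of the remaining values.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trees}]
By the matrix-tree theorem, $\tau(G)=|\det M|$ in model (L) with $N=n-1$. With probability $1-o(1)$, the Laplacian of $G$ differs from its expectation by $O(\sqrt{n\log n})$ in operator norm. Its $n-1$ largest eigenvalues are then all $(1+o(1))pn$, and so $\tau(G)=(pn)^ne^{o(n)}$. The first claim follows from \eqref{eq:atoms}.

In particular, $\tau$ takes at least $(pn)^ne^{-o(n)}$ values on graphs with $n$ vertices, for every fixed $p<1$. Letting $p$ tend to $1$ gives the lower bound $n^ne^{-o(n)}$, and Cayley's formula gives the upper bound.
\end{proof}

\end{document}
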